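\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\def\EE{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\ZZ{\mathbb{Z}}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{On the linear growth of the von Neumann entropy in random circuits with a conserved charge}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the entanglement produced in a chain of qubits by a brickwork circuit of independent, Haar distributed, charge-conserving gates. It has been predicted that the von Neumann entropy grows linearly in time, although the R\'enyi entropies of index larger than one do not. We prove this prediction. For product initial states with density bounded away from $0$ and $1$, the entropy of one half of a chain of $2L$ qubits is of order $\min(t,L)$ with high probability. We also show that, before saturation, the $e^{ct}$ largest Schmidt weights have expected sum at most $Ce^{-c\sqrt t}$. The proof combines a two-replica estimate with an interpolation argument over a sequence of scales.
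\end{abstract}

\section{Introduction}

We consider a chain of qubits indexed by $\Lambda=\{-L+1,\dots,L\}$, evolving under the random circuit
\begin{equation}\label{circuit}
\psi_t=U_tU_{t-1}\cdots U_1\psi_0 .
\end{equation}
The layer $U_k$ is a product of gates acting on the bonds $\{x,x+1\}\subset\Lambda$ with $x\equiv k \pmod 2$. The gates are independent. In the basis $--,\,-+,\,+-,\,++$ each of them has the block form
\begin{equation}\label{gate}
u=u^{(0)}\oplus u^{(1)}\oplus u^{(2)},
\end{equation}
where the blocks are independent and Haar distributed in $U(1)$, $U(2)$ and $U(1)$. The number of $+$ spins, called the charge, is conserved and spreads diffusively. Circuits of this type were introduced in \cite{KVH,RPK1} as minimal models of chaotic quantum dynamics with a conservation law.

Our subject is the entanglement between the two halves of the chain. For a unit vector $\varphi$, let $\lambda_1(\varphi)\ge\lambda_2(\varphi)\ge\cdots$ be its Schmidt weights, that is, the eigenvalues of its reduced density matrix on the sites $x\le0$. The von Neumann and R\'enyi entropies at time $t$ are
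\[
S_1(t)=-\sum_i\lambda_i(\psi_t)\log\lambda_i(\psi_t),\qquad
S_\alpha(t)=\frac1{1-\alpha}\log\sum_i\lambda_i(\psi_t)^\alpha ,
\]
and $S_\alpha$ is nonincreasing in $\alpha$. Kim and Huse \cite{KH} observed numerically that $S_1$ can grow linearly in a spin chain whose transport is diffusive. For Haar circuits without a conservation law, linear growth follows from $S_1\ge S_2$, since the mean purity $\EE e^{-S_2(t)}$ decays like $(4/5)^t$; see \cite{NVH}. This argument is not available for \eqref{gate}. Rakovszky, Pollmann and von Keyserlingk \cite{RPK2} found, by simulations and heuristics, that $S_\alpha$ grows only like $\sqrt t$ for $\alpha>1$, while $S_1$ still grows like $t$. Huang \cite{Hu} proved the bound $S_\alpha(t)=O(\sqrt{t\log t})$ for $\alpha>1$ and random product states in the $\sigma^x$ basis; see also \cite{ZL}. The slow growth is caused by voids: a component of the state in which a long interval is polarized has small weight, but remains almost unentangled for a long time. In particular, no bound on a moment $\sum_i\lambda_i^\alpha$ of fixed order $\alpha>1$ can imply linear growth. The linear growth of $S_1$ is generally accepted (see the review \cite{PV}, and \cite{RVJN} for recent numerical work), but to our knowledge it has not been proved.

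We prove it here. Theorem \ref{thm:entropy} shows that $S_1(t)$ is of order $\min(t,L)$ for a class of product states that includes the N\'eel state and the $\sigma^x$ product states. It is deduced from Theorem \ref{thm:spectrum}, which holds for arbitrary initial vectors and bounds the sum of the $e^{ct}$ largest Schmidt weights.

We first show that $T$ layers reduce the mean purity by a factor $e^{-c\sqrt T}$, for every input without large voids, however entangled (Proposition \ref{prop:base}). This estimate cannot be iterated at a fixed scale, because voids reappear. We therefore pass to longer and longer scales. At each step we tolerate larger voids, and we replace the purity by an interpolation norm closer to the Hilbert norm, which is less sensitive to rare components (Proposition \ref{prop:step}). The relative losses in the growth rate are summable.

Several ingredients have earlier sources. The description of the purity by a moving cut comes from \cite{NVH}, and two-replica averages of charge-conserving gates were computed in \cite{KVH,RPK1}. Exponential tilts built from the exclusion semigroup appear in the work \cite{GHM} on the parabolic Anderson model. Lemma \ref{lem:smooth} is a variant of the simultaneous smoothing of Drescher and Fawzi \cite{DF}, and Lemma \ref{lem:interp} is a form of the reiteration theorem of real interpolation \cite{BL}. Changing the density slightly from one scale to the next is a familiar device for dynamic random environments; see \cite{HHSST}.

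Section 2 collects the facts we need about the exclusion process and about norms attached to cuts. In Section 3 we state and prove the two theorems, and then establish the estimates on which they rest.

\section{Preliminaries}

Basis vectors are indexed by configurations $\sigma\in\{-1,1\}^\Lambda$, and a function of $\sigma$ is identified with a diagonal operator. Intervals are intervals of integers, and $m_I=|I|^{-1}\sum_{x\in I}\sigma_x$. Writing $\sigma_A=\prod_{x\in A}\sigma_x$, we set
\[
|F|_1=\sum_A|F_A|\qquad\text{for }F=\sum_AF_A\sigma_A .
\]
A \emph{block} of length $T$ is a product $U_{k+T}\cdots U_{k+1}$ of consecutive layers. Unless stated otherwise, $C$ denotes a universal constant that may change from line to line.

The following condition will be used in Theorem \ref{thm:entropy}. It holds for every periodic product state other than the two fully polarized ones, which remain unentangled forever.

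\begin{hypothesis}\label{hyp}
The unit vector $\psi_0$ is a product state, and there are $\kappa\in(0,\frac12]$ and $C_0\ge0$ such that, for every interval $I\subset\Lambda$,
\begin{equation}\label{density}
\Big|\sum_{x\in I}\langle\psi_0,\sigma_x\psi_0\rangle\Big|\le(1-2\kappa)|I|+C_0 .
\end{equation}
\end{hypothesis}

For a bond $b$, let $\sigma^b$ be $\sigma$ with the two spins of $b$ exchanged. Put $P_bF(\sigma)=\frac12(F(\sigma)+F(\sigma^b))$ and $D_b=1-P_b$. A gate $u$ on $b$ commutes with $P_bF$, and $\EE\, u^*Fu=P_bF$. Hence, for a block $V$ of length $T$,
\begin{equation}\label{first}
\EE\langle V\varphi,FV\varphi\rangle=\sum_\sigma|\varphi(\sigma)|^2\,\EE_\sigma F(\sigma(T)).
\end{equation}
Here $\sigma(n)$ is the exclusion process in which, layer after layer, the contents of the two sites of each bond are exchanged with probability $\frac12$. The next lemma is classical in continuous time; see \cite[Chapter VIII]{Li}.

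\begin{lemma}\label{lem:sep}
(i) Suppose that $\sigma(0)$ has a product law, possibly deterministic. Then, for all sets $A$, all intervals $I$ and all $a>0$,
\begin{gather}
\PP\big(\sigma_x(n)=1\text{ for all }x\in A\big)\le\prod_{x\in A}\PP(\sigma_x(n)=1),\label{negcor}\\
\PP\big(|m_I(n)-\EE m_I(n)|>a\big)\le2e^{-a^2|I|/2}.\label{hoeff}
\end{gather}
(ii) On $\ZZ$, follow the content of a site through $n\ge1$ layers, forward or backward in time. The law $p_n$ of its position has variance at most $n$, and
\begin{equation}\label{kernel}
\max_yp_n(y)\le\frac1{2\sqrt n},\qquad\sum_y|p_n(y+1)-p_n(y)|\le\frac1{\sqrt n}.
\end{equation}
\end{lemma}

\begin{proof}
The family of inequalities \eqref{negcor} is preserved by one random exchange. This follows from linearity if $A$ contains at most one site of the bond, and from $rr'\le(\frac{r+r'}2)^2$ if it contains both. The same is true for the spin value $-1$. Expanding the product in the indicators of the appropriate spin value gives $\EE\prod_{x\in I}e^{s\sigma_x(n)}\le\prod_{x\in I}\EE e^{s\sigma_x(n)}$ for all real $s$. Hoeffding's argument then gives \eqref{hoeff}.

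After $n$ layers the position is uniform on a bond whose location has made $n-1$ steps of a simple random walk. Thus $p_n$ is unimodal, and (ii) follows from $2^{-(n-1)}\max_k\binom{n-1}k\le n^{-1/2}$.
\end{proof}

The \emph{cut} $w$ separates the sites $x\le w$ from the sites $x>w$, and lets us view a vector $\varphi$ as a matrix. We write $\|\varphi\|$ for the Hilbert norm, $\|\varphi\|_w$ for the Schatten $4$-norm of this matrix, and
\[
Z_w(\varphi)=\|\varphi\|_w^4=\Tr(\varphi\varphi^*\varphi\varphi^*)
\]
for the unnormalized purity. By H\"older's inequality, $|\Tr(\varphi_1\varphi_2^*\varphi_3\varphi_4^*)|\le\prod_i\|\varphi_i\|_w$. We have $\|\varphi\|_w\le\|\varphi\|$, and a contraction acting on one side of the cut does not increase $\|\cdot\|_w$. It follows that
\begin{equation}\label{norms}
\|F\varphi\|_w\le|F|_1\|\varphi\|_w,\qquad\|O\varphi\|_w\le4\|\varphi\|_w,\qquad\|\varphi\|_{w\pm1}\le2\|\varphi\|_w
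\end{equation}
for every function $F$ and every contraction $O$ acting on a bond. For the second bound, write $O=\sum_{i,j}|i\rangle\langle j|\otimes O_{ij}$. For the third, split $\varphi$ according to the value of the spin between the two cuts.

\begin{definition}
The boxes of size $\ell$ are the intervals $[k\ell,(k+1)\ell-1]$, $k\in\ZZ$. A configuration is $(\ell,\kappa)$-regular on $I$ if $|m_B|\le1-\kappa$ for every box $B$ of size $\ell$ that meets $I$. A vector is $(\ell,\kappa)$-regular on $I$ if it is supported on such configurations.
\end{definition}

The orthogonal projection $\Pi$ onto these vectors satisfies
\begin{equation}\label{filter}
\|\Pi\varphi\|_w\le\ell\|\varphi\|_w .
\end{equation}
Indeed, at most one box is split by the cut. Fixing the charge of its left part writes $\Pi$ as a sum of at most $\ell$ tensor products of projections. We also note that if $\bar p$ is obtained by averaging a summable function $p$ over the boxes of size $\ell$, then
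\begin{equation}\label{average}
\sum_y|p(y)-\bar p(y)|\le\ell\sum_y|p(y+1)-p(y)| .
\end{equation}

Next we introduce the $K$-functional
\[
K_w(s,\varphi)=\min\{\|\varphi_0\|+s\|\varphi_1\|_w:\ \varphi=\varphi_0+\varphi_1\},\qquad s>0.
\]
It is a norm in $\varphi$, bounded by $\min(1,s)\|\varphi\|$. Since the cuts of a chain are nested, one decomposition can serve many cuts at once.

\begin{lemma}\label{lem:smooth}
Let $W$ be a finite set of cuts and $s>0$. Every $\varphi$ has a decomposition $\varphi=\varphi_0+\varphi_1$, depending continuously on $\varphi$, such that
\[
\|\varphi_0\|\le\sum_{v\in W}K_v(s,\varphi),\qquad s\max_{v\in W}\|\varphi_1\|_v\le\sum_{v\in W}K_v(s,\varphi).
\]
\end{lemma}

\begin{proof}
Assume $\varphi\ne0$ and put $M=s^{-1}\sum_{v\in W}K_v(s,\varphi)$. Let $N_v$ be the nearest point map, for the Hilbert norm, onto the convex set $\{Z_v\le M^4\}$. Then $\|N_v\varphi-\varphi\|\le K_v(s,\varphi)$. Since $N_v$ is nonexpansive, every vector $\chi$ satisfies
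\begin{equation}\label{nonexp}
\|N_v\chi-\varphi\|\le\|\chi-\varphi\|+K_v(s,\varphi).
\end{equation}
The Lagrange condition for $\chi'=N_v\chi$ reads $\chi=(1+\mu\chi'\chi'^*)\chi'$ with $\mu\ge0$. So $N_v\chi$ is obtained from $\chi$ by a contraction acting on the sites $x\le v$, and therefore $\|N_v\chi\|_{v'}\le\|\chi\|_{v'}$ for all $v'\ge v$. Apply the maps $N_v$, $v\in W$, to $\varphi$ in decreasing order of $v$, and call the result $\varphi_1$. Then $\|\varphi_1\|_v\le M$ for all $v\in W$, and \eqref{nonexp} bounds $\|\varphi-\varphi_1\|$.
\end{proof}

The following two-replica computation is the source of all entanglement production in the paper.

\begin{lemma}\label{lem:replica}
Let $u$ be a gate on $\{w,w+1\}$, and let $Q=\frac12(1-\sigma_w\sigma_{w+1})$. Then
\[
\EE Z_w(u\varphi)\le\frac12\sum_{v=w\pm1}\Big(Z_v(\varphi)-\frac13Z_v(Q\varphi)\Big).
\]
\end{lemma}

\begin{proof}
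Let $Q_n$ project onto charge $n$ on the bond, so that $Q_1=Q$. On two copies of the bond, let $X$ exchange the copies of the site $w$, and let $Y$ exchange the copies of both sites. The mean of $(u\otimes u)^*X(u\otimes u)$ is the Hilbert--Schmidt projection of $X$ onto the commutant of the operators $u\otimes u$. Since the three blocks in \eqref{gate} are independent, Schur's lemma shows that this commutant is spanned by the operators $Q_m\otimes Q_n$ and $(Q_m\otimes Q_n)Y$. The trace of $X$ against either of these is $2$ if $m=n=1$, is $0$ if $\{m,n\}=\{0,2\}$, and is $1$ otherwise. The mean is therefore $\sum_{m,n}c_{mn}(Q_m\otimes Q_n)(1+Y)$, where $c_{11}=\frac13$, $c_{02}=c_{20}=0$, and all other $c_{mn}$ equal $\frac12$.

For $v=w\pm1$, let $\rho_v^n$ be the reduced density matrix of $Q_n\varphi$ on the side of the cut $v$ that does not contain the bond. The purity is the expectation in $\varphi\otimes\varphi$ of the exchange of the two copies of either side. Hence
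\[
\EE Z_w(u\varphi)=\sum_{v=w\pm1}\sum_{m,n}c_{mn}\Tr(\rho_v^m\rho_v^n).
\]
For each $v$ the traces are nonnegative and add up to $Z_v(\varphi)$, and the one with $m=n=1$ equals $Z_v(Q\varphi)$.
\end{proof}

All random vectors below are bounded. For $0<\theta\le1$ we define
\[
[\varphi]_{\theta,w}=\sup_{s>0}s^{-\theta}\,\EE K_w(s,\varphi),\qquad[\varphi]_{\theta,w,T}=\max_{|v-w|\le T}[\varphi]_{\theta,v}.
\]
Since $K_w(s,\varphi)\le s\|\varphi\|_w$, with equality for $s\le1$, we have $[\varphi]_{1,w}=\EE\|\varphi\|_w$. Moreover, $[\varphi]_{\theta,w}\le1$ if $\|\varphi\|\le1$, and $[\Pi\varphi]_{\theta,w}\le\ell[\varphi]_{\theta,w}$ by \eqref{filter}.

A layer without a gate on $\{w,w+1\}$ leaves $Z_w$ unchanged. By Lemma \ref{lem:replica}, a block $V$ of length $T$ thus satisfies $\EE Z_w(V\varphi)\le\max_{|v-w|\le T}Z_v(\varphi)$ for deterministic $\varphi$. Applying this to the vector $\varphi_1$ of Lemma \ref{lem:smooth}, we get $\EE K_w(s,V\varphi)\le2\sum_{|v-w|\le T}K_v(s,\varphi)$. Consequently, if $\varphi$ is independent of the gates of $V$,
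\begin{equation}\label{noloss}
[V\varphi]_{\theta,w}\le(4T+2)[\varphi]_{\theta,w,T}.
\end{equation}
Our aim is to replace this polynomial factor by a small one for regular vectors.

\begin{definition}
Let $\ell\le T$. We say that $\mathcal P(\ell,\kappa,T,\theta,h)$ holds if
\[
[V\varphi]_{\theta,w}\le e^{-h}[\varphi]_{\theta,w,T}
\]
whenever $[w-4T,w+4T]\subset\Lambda$, $V$ is a block of length $T$, and $\varphi$ is a random vector that is independent of the gates of $V$ and $(\ell,\kappa)$-regular on $[w-3T,w+3T]$.
\end{definition}

As will be seen, the entropy produced by such a block is measured by $h/\theta$.

\section{Main results}

We begin with arbitrary initial vectors. Given $\kappa$, $c$ and $t$, let $\mathcal V_t$ be the set of configurations for which some interval $I\subset[-4t,4t]$ with $|I|\ge c\sqrt t$ satisfies $|m_I|>1-\kappa$. The weight of these configurations in a vector $\varphi$ is
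\[
\nu_t(\varphi)=\sum_{\sigma\in\mathcal V_t}|\varphi(\sigma)|^2 .
\]

\begin{theorem}\label{thm:spectrum}
For every $\kappa\in(0,1)$ there are $c>0$ and $t_0$ with the following property. If $t\ge t_0$, $L>4t$, $V$ is a block of length $t$ and $\varphi$ is a deterministic unit vector, then
\begin{equation}\label{main}
\EE\sum_{i\le e^{ct}}\lambda_i(V\varphi)\le2\nu_t(\varphi)+e^{-c\sqrt t}.
\end{equation}
\end{theorem}

\begin{proof}
Let $A_0$ and $c_1$ be the constants of Proposition \ref{prop:base} below for the parameter $\kappa/2$. Set
\[
\delta=\min(\kappa/1000,\,A_0^{-1/2}),\qquad\gamma=\min(c_1,\,2^{-20}\delta\kappa^2).
\]
Let $R\ge3/\delta$ be a large integer, to be fixed in terms of $\kappa$, and put $R_j=8^jR$. For $t\ge2R^2$ choose $J$ with $2R_J^2\le t<128R_J^2$. For $0\le j\le J$ let $a_j=2^{-\min(j,J-j)/5}$, so that $\sum_ja_j\le16$, and define
\[
\ell_j=\lfloor\delta a_j^2R_j\rfloor,\qquad h_j=\gamma a_j^4R_j,\qquad n_j=\lceil a_jR_j^2\rceil,\qquad\Delta_j=\kappa a_j/32,
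\]
\[
T_0=R^2,\quad T_{j+1}=64T_j+n_j,\qquad\kappa_0=\kappa/2,\quad\kappa_{j+1}=\kappa_j+\Delta_j .
\]
Then $R_j^2\le T_j\le2R_j^2$, $\kappa_j\le\kappa$ and $3\le\ell_j\le T_j$. For $j<J$, the bounds $2^{-1/5}\le a_{j+1}/a_j\le2^{1/5}$ give
\begin{equation}\label{param}
4\le\frac{h_{j+1}}{h_j}\le14,\qquad\frac{2\ell_{j+1}}{\Delta_j}\le a_jR_j\le\sqrt{n_j},\qquad\frac{\ell_j\Delta_j^2}{32}\ge2^{-16}\delta\kappa^2a_j^4R_j\ge16h_j .
\end{equation}
Put $\varepsilon_j=6h_j^{-1}\log T_{j+1}$. Since $h_j\ge\gamma4^jR$, we can fix $R$, independently of $J$, so that $\sum_{j<J}\varepsilon_j\le\frac14$. Note that $\log\ell_j\le\varepsilon_jh_j$. Finally, let $\theta_0=1$ and
\[
\frac{\theta_{j+1}}{\theta_j}=\frac{h_{j+1}+6\log T_{j+1}}{64(h_j-\log\ell_j)} .
\]
The numerator is at most $16h_j$, so this ratio is at most $\frac13$.

Proposition \ref{prop:base} gives $\mathcal P(\ell_j,\kappa_j,T_j,\theta_j,h_j)$ for $j=0$. By \eqref{param} and Proposition \ref{prop:step} below, this property passes from $j$ to $j+1$, so it holds for $j=J$. Furthermore $h_{j+1}/\theta_{j+1}\ge64(1-\varepsilon_j)^2h_j/\theta_j$. Since $a_0=a_J=1$, we obtain
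\begin{equation}\label{top}
\frac{h_J}{\theta_J}\ge\frac{64^J\gamma R}2\ge\frac{\gamma t}{256R},\qquad h_J\ge\frac{\gamma\sqrt t}{12},\qquad\ell_J\ge\frac{\delta\sqrt t}{24}.
\end{equation}

Take $c=\min(\delta/24,\gamma/(128R))$. Let $\Pi$ project onto the vectors that are $(\ell_J,\kappa_J)$-regular on $[-3t,3t]$, so that $\|\varphi-\Pi\varphi\|^2\le\nu_t(\varphi)$. We apply the property just proved to the first $T_J$ layers of $V$, and \eqref{noloss} to the remaining ones. This gives
\[
[V\Pi\varphi]_{\theta_J,0}\le(4t+2)e^{-h_J}.
\]
If $E$ is a projection of rank at most $k$ acting on the left half of the chain, H\"older's inequality gives $\|E\chi\|\le k^{1/4}\|\chi\|_0$ for every $\chi$. Hence $\|E\chi\|\le K_0(k^{1/4},\chi)$. With $s=e^{ct/4}$ it follows that
\[
\Big(\sum_{i\le e^{ct}}\lambda_i(V\varphi)\Big)^{1/2}\le\nu_t(\varphi)^{1/2}+K_0(s,V\Pi\varphi).
\]
The last term is at most $1$, and $s^{\theta_J}\le e^{h_J/2}$ by \eqref{top}. The left side of \eqref{main} is therefore at most $2\nu_t(\varphi)+2(4t+2)e^{-\gamma\sqrt t/24}$. This proves \eqref{main} for large $t$.
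\end{proof}

We can now determine the order of the entropy at all times.

\begin{theorem}\label{thm:entropy}
Assume Hypothesis \ref{hyp}. There are $c=c(\kappa)>0$ and $C=C(\kappa,C_0)$ such that, for all $L$ and $t$, with $\tau=\min(t,L)$,
\begin{equation}\label{entropy}
\PP\big(c\tau\le S_\alpha(t)\le\tau\log2\ \text{ for all }0<\alpha\le1\big)\ge1-Ce^{-c\sqrt\tau}.
\end{equation}
On the infinite chain, almost surely,
\[
c\le\liminf_{t\to\infty}\frac{S_1(t)}t\le\limsup_{t\to\infty}\frac{S_1(t)}t\le\log2 .
\]
\end{theorem}

\begin{proof}
Each of the $\lfloor t/2\rfloor$ gates on $\{0,1\}$ multiplies the Schmidt rank by at most $4$, and this rank never exceeds $2^L$. This gives the upper bound.

Start the exclusion process from the product law $|\psi_0(\sigma)|^2$. A random exchange across an end of $I$ replaces the mean of $\sum_{x\in I}\sigma_x$ by the average of the corresponding means for two intervals, of lengths $|I|-1$ and $|I|+1$. So the bound \eqref{density} on these means holds at all times. Let $n=\lfloor\tau/5\rfloor$, which we may assume large by increasing $C$, and let $c$ be as in Theorem \ref{thm:spectrum}. Every interval with $|I|\ge c\sqrt n$ then has $|\EE m_I|\le1-\frac32\kappa$. By \eqref{first} and \eqref{hoeff},
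\[
\EE\,\nu_n(\psi_{t-n})\le2(8n+1)^2e^{-c\kappa^2\sqrt n/8}.
\]
Apply Theorem \ref{thm:spectrum} to the last $n$ layers, conditionally on the earlier ones. It shows that $W=\sum_{i\le e^{cn}}\lambda_i(\psi_t)$ has mean at most $Ce^{-c'\sqrt n}$, with $c'=c'(\kappa)>0$. Since $\lambda_i\le1/i$, we have $S_1(t)\ge cn(1-W)$. Markov's inequality and the monotonicity of $S_\alpha$ give \eqref{entropy}, with a smaller $c$.

For a product initial state, the Schmidt weights at time $t$ depend only on the backward light cone of the cut, and so are the same for all $L>t$. This defines $S_1(t)$ on the infinite chain. The last assertion follows from the Borel--Cantelli lemma.
\end{proof}

It remains to prove the two propositions. The first one starts the induction.

\begin{proposition}\label{prop:base}
For every $\kappa\in(0,1)$ there are $A_0\ge1$ and $c_1>0$ such that $\mathcal P(\ell,\kappa,T,1,c_1\sqrt T)$ holds whenever $T\ge A_0\ell^2$.
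\end{proposition}

\begin{proof}
Let $\mathcal R$ be the space of vectors that are $(\ell,\kappa)$-regular on $[w-T,w+T]$. It is enough to find $c_2=c_2(\kappa)>0$ such that, for deterministic $\varphi\in\mathcal R$ and $T/\ell^2$ large,
\begin{equation}\label{purity}
\EE Z_w(V\varphi)\le e^{-c_2\sqrt T}\max_{|v-w|\le T}Z_v(\varphi).
\end{equation}
Indeed, for random $\varphi$ this gives $[V\varphi]_{1,w}\le(2T+1)e^{-c_2\sqrt T/4}[\varphi]_{1,w,T}$, and we take $c_1=c_2/8$ and $A_0$ large.

Number the layers of $V$ backward in time, from $1$ to $T$. We may assume that layer $1$ contains the bond $\{w,w+1\}$. Otherwise we drop it and replace $T$ by $T-1$, which only affects the constants. For layer $k$ put
\[
P_k=\prod_bP_b,\qquad\mathcal E_k(F)=\sum_b|D_bF|_1^2,
\]
where $b$ runs over the bonds of the layer. Fix $\beta\in(0,1]$. To each path $w_1=w$, $w_{k+1}=w_k\pm1$ we attach the functions
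\[
F_0=0,\qquad F_k=P_kF_{k-1}+\beta\sigma_{w_k}\sigma_{w_k+1}.
\]
The bond $\{w_k,w_k+1\}$ belongs to layer $k$. We may therefore apply Lemma \ref{lem:layer} below to the layers $1,\dots,T$ in turn, and obtain
\begin{equation}\label{paths}
\EE Z_w(V\varphi)\le\max_{\text{paths}}\ \exp\Big(-4\beta T+C\beta^2T+C\sum_{k=1}^T\mathcal E_k(F_{k-1})\Big)Z_{w_{T+1}}(e^{F_T}\varphi).
\end{equation}

Fix a path. We have $F_k=\beta\sum_{i\le k}P_k\cdots P_i(\sigma_{w_i}\sigma_{w_i+1})$, and the $i$th term of this sum is a translate of the function $f_{k-i+1}$ of Lemma \ref{lem:pair} below. By Minkowski's inequality, \eqref{pair1} and \eqref{pair2},
\begin{equation}\label{energy}
\mathcal E_k(F_{k-1})^{1/2}\le4\beta\sum_{n\le T}n^{-1/4}\sqrt{d_n}\le C\beta T^{1/4}.
\end{equation}

Next we bound $F_T$ as an operator on $\mathcal R$ with the norm $\|\cdot\|_v$, where $v=w_{T+1}$. This space is invariant under diagonal operators. Write the relevant translate of $f_n$ as $\sum_{x,y}g(x,y)\sigma_x\sigma_y$, where $g$ is the corresponding translate of $g_n$. It is a symmetric probability on $[w-T,w+T]^2$. Averaging $g$ over boxes in each variable, and using \eqref{average} and \eqref{pair3}, we get
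\[
\Big|\sum_{x,y}g(x,y)\sigma_x\sigma_y-\sum_{B,B'}g(B\times B')\,m_Bm_{B'}\Big|_1\le4\ell\big(\sqrt{d_n}+n^{-1/2}\big).
\]
Every $m_B$ has norm at most $1$, by \eqref{norms}. Suppose that $B$ meets $[w-T,w+T]$ and is not split by the cut $v$. Then $m_B$ agrees on $\mathcal R$ with the one-sided operator $m_B\mathbf 1_{\{|m_B|\le1-\kappa\}}$, so its norm is at most $1-\kappa$. The box that is split, if there is one, has $g(B\times\ZZ)\le\ell/\sqrt n$ by \eqref{kernel}. Summing over $n$ and using \eqref{pair1}, we see that the norm of $F_T$ is at most
\[
\beta\sum_{n\le T}\Big(1-\kappa+5\ell\big(\sqrt{d_n}+n^{-1/2}\big)\Big)\le\beta\big((1-\kappa)T+C\ell\sqrt T\big)\le\beta T(1-\kappa/2),
\]
provided that $T/\ell^2$ is large in terms of $\kappa$. Hence $Z_v(e^{F_T}\varphi)\le e^{4\beta T(1-\kappa/2)}Z_v(\varphi)$.

Insert this bound and \eqref{energy} in \eqref{paths}. The total exponent is at most $-2\kappa\beta T+C_1\beta^2T^{3/2}$, with a universal $C_1\ge1$. The choice $\beta=\kappa/(C_1\sqrt T)$ proves \eqref{purity}.
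\end{proof}

The second proposition is the passage from one scale to the next.

\begin{proposition}\label{prop:step}
Assume $\mathcal P(\ell,\kappa,T,\theta,h)$, with $3\le\ell\le T$ and $h\ge\log\ell$. Let $0<\Delta<1-\kappa$ and $0<\theta'\le\theta/2$. Let $\ell'$ and $n$ be positive integers with $\sqrt n\ge2\ell'/\Delta$, and put $T'=64T+n$. Then $\mathcal P(\ell',\kappa+\Delta,T',\theta',h')$ holds with
\[
h'=\min\Big\{64\,\frac{\theta'}\theta\,(h-\log\ell),\ \frac{\ell\Delta^2}{32}\Big\}-6\log T' .
\]
\end{proposition}

\begin{proof}
Write a block of length $T'$ as $V=V_{64}\cdots V_1V_0$, where $V_0$ has length $n$ and the other factors have length $T$. Let $\Pi$ project onto the vectors that are $(\ell,\kappa)$-regular on $[w-66T,w+66T]$, and set
\[
G=V_{64}\Pi V_{63}\Pi\cdots V_1\Pi V_0 .
\]
Let $\varphi$ be independent of the gates of $V$ and $(\ell',\kappa+\Delta)$-regular on $[w-3T',w+3T']$. Clearly $\|G\varphi\|\le\|\varphi\|$. We use the assumption and \eqref{filter} for each factor $V_i\Pi$, and \eqref{noloss} for $V_0$ and for $V$. This gives
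\begin{equation}\label{good}
[G\varphi]_{\theta,w}\le6T'e^{-64(h-\log\ell)}[\varphi]_{\theta,w,T'},\qquad[(V-G)\varphi]_{\theta,w}\le12T'[\varphi]_{\theta,w,T'}.
\end{equation}

We now show that $(V-G)\varphi$ is small in the Hilbert norm. By telescoping,
\[
\|(V-G)\varphi\|\le\sum_{i=0}^{63}\|(1-\Pi)V_i\cdots V_0\varphi\| .
\]
Start the exclusion process from a configuration $\sigma$ in the support of $\varphi$. Let $|x-w|\le67T$ and $n\le k\le T'$. Then $\EE\sigma_x(k)=\sum_yp_k(y)\sigma_y$, where $p_k$ is the law of the backward walk from $x$. This law is supported in $[w-3T',w+3T']$. Averaging it over the boxes of size $\ell'$, and using \eqref{average} and \eqref{kernel}, we find
\[
|\EE\sigma_x(k)|\le1-\kappa-\Delta+\ell'/\sqrt n\le1-\kappa-\Delta/2 .
\]
The projection $\Pi$ involves at most $3T'$ boxes, all within distance $67T$ of $w$. By \eqref{hoeff}, each of them has $|m_B(k)|>1-\kappa$ with probability at most $2e^{-\ell\Delta^2/8}$. Using \eqref{first} conditionally on $\varphi$, and $T'\ge192$, we conclude that
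\begin{equation}\label{bad}
\EE\|(V-G)\varphi\|\le64\sqrt{6T'}\,e^{-\ell\Delta^2/16}\,\EE\|\varphi\|\le T'^2e^{-\ell\Delta^2/16}\,\EE\|\varphi\| .
\end{equation}

Finally, apply Lemma \ref{lem:interp} below to $G$ and to $V-G$ separately. Its prefactor is $3\ell'(2T'+1)\le9T'^2$. Since $\theta'/\theta\le\frac12$, the bounds \eqref{good} and \eqref{bad} yield
\[
[V\varphi]_{\theta',w}\le\Big(54T'^3e^{-64(\theta'/\theta)(h-\log\ell)}+108T'^5e^{-\ell\Delta^2/32}\Big)[\varphi]_{\theta',w,T'}.
\]
The factor in parentheses is at most $e^{-h'}$.
\end{proof}

We finish with the three lemmas quoted above. The first moves an exponential tilt through one layer. Its point is that the gain is linear in $\beta$, while all the errors are quadratic.

\begin{lemma}\label{lem:layer}
Let $U$ be a layer containing the bond $\{w,w+1\}$. Put $P=\prod_bP_b$ and $\mathcal E(F)=\sum_b|D_bF|_1^2$, where $b$ runs over its bonds. For every real function $F$, every $\beta\in[0,1]$ and every vector $\varphi$,
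\[
\EE Z_w(e^FU\varphi)\le e^{-4\beta+C\beta^2+C\mathcal E(F)}\ \frac12\sum_{v=w\pm1}Z_v\big(e^{PF+\beta\sigma_w\sigma_{w+1}}\varphi\big).
\]
\end{lemma}

\begin{proof}
Let $u$ be the gate on a bond $b$, and put $D=D_bF$ and $a=|D|_1$. Then $e^Fu=e^Due^{P_bF}$. With $Q$ as in Lemma \ref{lem:replica}, we claim that every vector $\chi$ satisfies
\begin{align}
\EE Z_w(e^Du\chi)&\le e^{Ca^2}Z_w(\chi)&&\text{if }b\ne\{w,w+1\},\label{bulk}\\
\EE Z_w(e^Du\chi)&\le e^{C(a^2+\beta^2)}\,\frac12\sum_{v=w\pm1}Z_v(e^{-2\beta Q}\chi)&&\text{if }b=\{w,w+1\}.\label{wall}
\end{align}
The lemma follows by averaging the gates one at a time, leaving $\{w,w+1\}$ for last. Indeed, averaging $F$ over the other bonds of the layer does not increase $|D_bF|_1$, and $e^{-2\beta Q}=e^{-\beta}e^{\beta\sigma_w\sigma_{w+1}}$.

We may assume $a\le1$. Otherwise \eqref{norms} removes $e^D$ at the cost $e^{4a}\le e^{4a^2}$, and we are in the case $D=0$.

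In \eqref{bulk} the gate acts on one side of the cut. So $Z_w(e^Du\chi)=Z_w(e^X\chi)$, where $X=u^*Du$ has operator norm at most $a$ with respect to $\|\cdot\|_w$. Expanding the quartic form, we see that $Z_w(e^X\chi)$ equals $Z_w(\chi)$, plus a term that is real-linear in $X$, plus an error bounded by $Ca^2Z_w(\chi)$. Since $\EE X=P_bD=0$, this proves \eqref{bulk}.

For \eqref{wall}, put $\chi_0=u(1-Q)\chi$ and $\chi_1=uQ\chi$. The function $D$ vanishes where $Q$ does, so $e^Du\chi=\chi_0+e^D\chi_1$. The law of $u$ is unchanged if its middle block is multiplied by a phase. Hence, in the expansions of $Z_w(\chi_0+e^D\chi_1)$ and $Z_w(\chi_0+\chi_1)$, the terms containing $\chi_1$ an odd number of times have mean zero. The terms without $\chi_1$ agree. Since $\|e^D\chi_1-\chi_1\|_w\le2a\|\chi_1\|_w$, the bounds \eqref{norms} give, for each $v=w\pm1$,
\[
\EE Z_w(e^Du\chi)-\EE Z_w(u\chi)\le Ca\|Q\chi\|_v^2\|\chi\|_v^2\le\tfrac16Z_v(Q\chi)+Ca^2Z_v(\chi).
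\]
Together with Lemma \ref{lem:replica}, this yields
\begin{equation}\label{wall2}
\EE Z_w(e^Du\chi)\le\frac12\sum_{v=w\pm1}\Big((1+Ca^2)Z_v(\chi)-\tfrac16Z_v(Q\chi)\Big).
\end{equation}
Let $\rho$ and $\rho^1$ be the reduced density matrices of $\chi$ and $Q\chi$ on the side of the cut $v$ that does not contain $b$. With $\mu=1-e^{-4\beta}\le4\beta$,
\begin{align*}
Z_v(e^{-2\beta Q}\chi)=\Tr(\rho-\mu\rho^1)^2&\ge Z_v(\chi)-2\mu\sqrt{Z_v(\chi)Z_v(Q\chi)}\\
&\ge(1-6\mu^2)Z_v(\chi)-\tfrac16Z_v(Q\chi).
\end{align*}
Each summand in \eqref{wall2} is thus at most $Z_v(e^{-2\beta Q}\chi)+C(a^2+\beta^2)Z_v(\chi)$. Since $Z_v(\chi)\le e^{8\beta}Z_v(e^{-2\beta Q}\chi)$, we obtain \eqref{wall}.
\end{proof}

\begin{lemma}\label{lem:pair}
On $\ZZ$, place two particles on a bond of the first layer, and let $q_n$ be the law of the set they occupy after $n\ge1$ layers. Put $f_n=\sum_Aq_n(A)\sigma_A$. Put $g_n(x,y)=\frac12q_n(\{x,y\})$ for $x\ne y$, and $g_n(x,x)=0$. There are numbers $d_n\ge0$ such that
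\begin{gather}
\sum_{n\le T}\sqrt{d_n}\le C\sqrt T,\qquad\sum_{n\le T}n^{-1/4}\sqrt{d_n}\le CT^{1/4},\label{pair1}\\
\sum_b|D_bf_n|_1^2\le16\,n^{-1/2}d_n,\label{pair2}\\
\sum_{x,y}|g_n(x+1,y)-g_n(x,y)|\le2\sqrt{d_n}+2n^{-1/2},\label{pair3}
\end{gather}
where $b$ runs over all bonds.
\end{lemma}

\begin{proof}
Let $\pi_n(x)$ be the probability that $x$ is occupied. By Lemma \ref{lem:sep}, $\pi_n\le n^{-1/2}$ and $q_n(\{x,y\})\le\pi_n(x)\pi_n(y)\le1/n$. So the Shannon entropy $H_n$ of $q_n$ is at least $\log n$. The position of each particle has variance at most $n$, and hence entropy at most $\frac12\log n+C$. Thus $H_n\le\log n+C$.

Set $d_n=H_{n+1}-H_n$. Since $q_{n+1}$ is the average of $q_n$ over the group generated by the exchanges of layer $n+1$,
\[
d_n=\sum_Aq_n(A)\log\frac{q_n(A)}{q_{n+1}(A)}\ge\sum_A\Big(\sqrt{q_n(A)}-\sqrt{q_{n+1}(A)}\Big)^2 .
\]
We have $\sum_{N\le n<2N}d_n\le C$, and \eqref{pair1} follows from the Cauchy--Schwarz inequality on dyadic intervals.

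Every bond belongs to layer $n$ or to layer $n+1$. In the first case $D_bf_n=0$. In the second case $D_bf_n=D_b(f_n-f_{n+1})$, so that
\begin{equation}\label{grad}
|D_bf_n|_1\le\sum_{A\cap b\ne\emptyset}|q_n(A)-q_{n+1}(A)| .
\end{equation}
Now $\sum_{A\cap b\ne\emptyset}(\sqrt{q_n(A)}+\sqrt{q_{n+1}(A)})^2\le8n^{-1/2}$, and each $A$ meets at most two bonds of a layer. The Cauchy--Schwarz inequality therefore gives \eqref{pair2}. Summing \eqref{grad} over $b$ also gives
\[
\sum_b|D_bf_n|_1\le2\sum_A|q_n(A)-q_{n+1}(A)|\le4\sqrt{d_n}.
\]
In \eqref{pair3}, the terms with $y\notin\{x,x+1\}$ add up to $\frac12\sum_b|D_bf_n|_1$. The other terms add up to $\sum_xq_n(\{x,x+1\})\le\sum_x\pi_n(x)\pi_n(x+1)\le2n^{-1/2}$.
\end{proof}

\begin{lemma}\label{lem:interp}
Let $G$ be a linear operator determined by a family of gates. Call a random vector admissible if it is independent of these gates and $(\ell,\kappa)$-regular on a given interval. Suppose that $M_0,M_1>0$ and that all admissible $\varphi$ satisfy
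\[
\EE\|G\varphi\|\le M_0\,\EE\|\varphi\|,\qquad[G\varphi]_{\theta,w}\le M_1[\varphi]_{\theta,w,T}.
\]
Then, for $0<\theta'\le\theta$ and all admissible $\varphi$,
\[
[G\varphi]_{\theta',w}\le3\ell(2T+1)\,M_0^{1-\theta'/\theta}M_1^{\theta'/\theta}\,[\varphi]_{\theta',w,T}.
\]
\end{lemma}

\begin{proof}
Normalize $[\varphi]_{\theta',w,T}=1$, and put $N=\ell(2T+1)$. Apply Lemma \ref{lem:smooth} with a parameter $r>0$ to the cuts $|v-w|\le T$, and project both pieces onto the regular vectors. By \eqref{filter}, we obtain admissible vectors with $\varphi=\varphi_0+\varphi_1$ and
\[
\EE\|\varphi_0\|\le Nr^{\theta'},\qquad\EE\|\varphi_1\|_v\le Nr^{\theta'-1}\quad\text{for }|v-w|\le T .
\]
For $s\le r$ we use $\EE K_v(s,\varphi_1)\le sNr^{\theta'-1}$. For $s\ge r$ we use
\[
\EE K_v(s,\varphi_1)\le\EE K_v(s,\varphi)+\EE\|\varphi_0\|\le s^{\theta'}+Nr^{\theta'}.
\]
Together these give $[\varphi_1]_{\theta,w,T}\le2Nr^{\theta'-\theta}$. Hence, for all $s,r>0$,
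\[
\EE K_w(s,G\varphi)\le\EE\|G\varphi_0\|+\EE K_w(s,G\varphi_1)\le NM_0r^{\theta'}+2NM_1s^\theta r^{\theta'-\theta}.
\]
The choice $r=s(M_1/M_0)^{1/\theta}$ completes the proof.
\end{proof}

\begin{remark}
By the Eckart--Young theorem, the sum in \eqref{main} is the largest squared overlap of $V\varphi$ with a unit vector of Schmidt rank at most $e^{ct}$. So, despite the slow growth of the higher R\'enyi entropies, a matrix product state needs exponentially large bond dimension to approximate $\psi_t$ with any fixed fidelity. For random $\sigma^x$ product states, the result of \cite{Hu} gives $\lambda_1(\psi_t)\ge e^{-O(\sqrt{t\log t})}$ with high probability. Hence the term $e^{-c\sqrt t}$ in \eqref{main} cannot be replaced by $e^{-t^a}$ with $a>\frac12$.
\end{remark}

\begin{remark}
We have determined the order of growth only. The constant $c$ is far from optimal, and we do not prove that $S_1(t)/t$ converges. The argument is specific to one dimension, because Lemma \ref{lem:smooth} requires nested cuts.
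\end{remark}

\end{document}
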